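\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}

\begin{document}
\title[A sharp upper bound for the first Robin eigenvalue]
{A sharp upper bound for the first Robin eigenvalue of convex sets
with negative boundary parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every dimension $n\ge3$ and for every negative value
of the boundary parameter, the ball is the only maximizer of the first
Robin eigenvalue of the Laplacian among convex sets of given volume.
This settles Bareket's conjecture for convex sets in these dimensions,
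where it was known for small values of the parameter. The proof
combines a modification of the classical web functions with an
estimate of the distance from the ball by the mean width.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega$ be a bounded Lipschitz domain of $\R^n$ and let
$\alpha>0$. We study the Robin problem with boundary parameter
$-\alpha$,
\[
\left\{\begin{array}{ll}
-\Delta u=\lambda u&\text{in }\Omega,\\[.1cm]
\de_\nu u-\alpha u=0&\text{on }\de\Omega,
\end{array}\right.
\]
whose first eigenvalue is the negative number
\begin{equation}\label{ray}
\lambda(\alpha,\Omega)=\min_{u\in H^1(\Omega)\setminus\{0\}}
\frac{\int_\Omega|Du|^2dx-\alpha\int_{\de\Omega}u^2d\mathcal H^{n-1}}
{\int_\Omega u^2dx}.
\end{equation}

Sharp upper bounds for first eigenvalues are classically obtained from
web functions, that is, functions of the distance to the boundary. For
the Dirichlet problem the method goes back to P\'olya \cite{po} and to
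Payne and Weinberger \cite{pw}. It was extended to convex sets of any
dimension in \cite{bnt}, and to anisotropic operators by Della Pietra
and Gavitone \cite{dpg}. All these estimates involve the perimeter,
and the natural set of comparison is the ball with the same perimeter
as $\Omega$.

For \eqref{ray} one expects a bound in terms of the volume alone. Let
$\Omega^\#$ be a ball with $|\Omega^\#|=|\Omega|$. In 1977 Bareket
\cite{ba} conjectured, in the plane, the reverse Faber--Krahn
inequality
\begin{equation}\label{conj}
\lambda(\alpha,\Omega)\le\lambda(\alpha,\Omega^\#),
\end{equation}
which was later proposed in every dimension in \cite{bd}. Ferone,
Nitsch and Trombetti \cite{fnt1} proved it for domains close to a
ball. Freitas and Krej\v ci\v r\'ik \cite{fk} proved it in the plane
for small $\alpha$, and showed that spherical shells violate it for
large $\alpha$. In $\R^3$ it fails even among domains diffeomorphic to
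a ball, as follows from \cite{fnt2,pp}. For $n\ge3$ the question has
therefore been posed for convex sets (see \cite{afk,gkp}).

If $\Omega^\#$ is replaced by the ball with the same perimeter, one
obtains a weaker inequality, proved in \cite{afk} for planar domains
and in \cite{bfnt} for convex sets. Zhao \cite{zh} has recently
carried the underlying comparison of perimeters over to nonconvex
domains. As for \eqref{conj} itself, Pankrashkin and Popoff \cite{pp}
obtained it for a fixed smooth star-shaped domain when $\alpha$
exceeds a threshold depending on the domain. The closest result to
ours is due to Gavitone, Krej\v ci\v r\'ik and Paoli \cite{gkp}, who
proved \eqref{conj} for all convex sets when $\alpha$ is below a
threshold depending on the dimension and the volume.

Here we remove every restriction on $\alpha$. Our main result (Theorem
\ref{main}) is the following.
\begin{quote}
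\emph{If $n\ge3$, inequality \eqref{conj} holds for every bounded
convex open set of $\R^n$ and every $\alpha>0$, with equality only for
balls.}
\end{quote}

Let us describe the idea. For large $\alpha$ a web function detects
the average of the mean curvature of $\de\Omega$, and this can be
smaller than the mean curvature of $\de\Omega^\#$. By Minkowski's
formula, the average weighted with the support function $h$ is never
smaller; this is the observation used in \cite{pp}. We turn it into a
test function whose level sets are still parallel to one another, but
reach each supporting hyperplane of $\Omega$ at a level depending on
$h$. The Aleksandrov--Fenchel inequality bounds the perimeters of
these sets from above, and the Brunn--Minkowski inequality bounds
their volumes from below. We gain a term proportional to the
isoperimetric deficit, and we lose a term measuring the distance of
$\Omega$ from a ball. The latter is controlled by the mean width,
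which in turn is controlled by the perimeter whenever web functions do
not already give the result.

Section 2 collects the facts we need on convex bodies and on the
radial eigenfunction. In Section 3 we estimate the distance from the
ball. The test functions are constructed in Section 4, and the main
theorem is proved in Section 5.

\section{Notation and preliminaries}
We always assume $n\ge3$ and put $m=n-1$. We write $B_s$ for the ball
of radius $s$ centered at the origin, $B=B_1$, $\kappa_n=|B|$, $P$ for
the perimeter, and $\fint$ for a mean value. Since
$\lambda(\alpha,t\Omega)=t^{-2}\lambda(t\alpha,\Omega)$, we may and do
suppose that
\[
\Omega\text{ is a bounded convex open set with }|\Omega|=\kappa_n
\text{ and centroid at the origin.}
\]
Its support function is denoted by $h$.

\subsection{Quermassintegrals and area measures}
We refer to \cite{sch} for this material. The normalized
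quermassintegrals $w_j$ are defined by
$|\Omega+tB|=\kappa_n\sum_j\binom nj w_jt^j$. Thus
\[
w_0=w_n=1,\qquad P(\Omega)=n\kappa_nw_1,\qquad
w_{n-1}=\fint_{S^{n-1}}h .
\]
By the Aleksandrov--Fenchel inequality,
\begin{equation}\label{lc}
\text{the sequence }\log w_0,\dots,\log w_n\text{ is concave.}
\end{equation}
We set
\[
a=w_1-1,\qquad \delta=w_{n-1}-1,\qquad X=w_1-w_2,\qquad
\mu=\frac{w_2}{w_1}.
\]
If $\Omega$ is not a ball, then $w_1>1$ by the isoperimetric
inequality, and \eqref{lc} gives $w_j>1$ for $0<j<n$.

Let $\sigma=S_{n-2}(\Omega,\cdot)/P(\Omega)$, where $S_{n-2}$ is the
area measure of order $n-2$ on $S^{n-1}$. Then
\begin{equation}\label{sigma}
\int d\sigma=\mu,\qquad \int h\,d\sigma=1 .
\end{equation}
The Aleksandrov--Fenchel inequality for the mixed volume
$V(K,\Omega,\dots,\Omega,B)$ says that every convex body $K$, with
support function $h_K$, satisfies
\begin{equation}\label{af}
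\left(\frac{P(K)}{P(\Omega)}\right)^{1/m}\le\int h_K\,d\sigma .
\end{equation}

Finally, let $h_*$ be the support function of $\Omega$ with respect to
its Steiner point, and put
\[
\eta=\Big(\fint_{S^{n-1}}h_*^2\Big)^{1/2}-1 .
\]
We have $w_{n-2}=\fint(h_*^2-|\nabla h_*|^2/m)$. Moreover $h_*$ has no
spherical harmonics of degree one, so that
$\fint|\nabla h_*|^2\ge2n\fint(h_*-w_{n-1})^2$. Hence
$\fint(h_*-w_{n-1})^2\le\frac{n-1}{n+1}(w_{n-1}^2-w_{n-2})$, and
\begin{equation}\label{eta}
\eta\le\delta+\frac{n-1}{2(n+1)}\,\frac{w_{n-1}^2-w_{n-2}}{w_{n-1}} .
\end{equation}

\subsection{The eigenvalue problem in the ball}
Write $\lambda(\alpha,B)=-k^2$ and
\[
J(u)=\alpha\int_{\de\Omega}u^2d\mathcal H^{n-1}
-\int_\Omega\big(|Du|^2+k^2u^2\big)dx .
\]
By \eqref{ray}, $\lambda(\alpha,\Omega)<\lambda(\alpha,B)$ as soon as
$J(u)>0$ for some $u$.

The first eigenfunction of $B$ is $v(|x|)$, where $v$ is the positive
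solution on $[0,+\infty[$ of $(r^mv')'=k^2r^mv$ with $v'(0)=0$ and
$v(1)=1$. We put
\[
\varphi=\frac{v'}v,\qquad Y=r^2\varphi',\qquad G=r^mv^2,\qquad
g=k^2-\alpha^2 .
\]
Then $\varphi>0$ for $r>0$, $\varphi(1)=\alpha$, and
\begin{equation}\label{ric}
\varphi'+\varphi^2+\frac mr\varphi=k^2 .
\end{equation}

\begin{lemma}\label{bessel}
On $]0,+\infty[$ the function $Y$ is increasing with $0<Y<m/2$, the
function $\varphi/r$ is nonincreasing, and $G$ is log-concave.
Moreover $m\alpha\le g\le n\alpha$.
\end{lemma}
\begin{proof}
Differentiating \eqref{ric} we find
\[
Y'=\varphi\,(m-2Y)-(m-2)\frac Yr .
\]
Near the origin $Y$ and $Y'$ are positive and $Y$ is small. The
equation shows that $Y$ cannot vanish. Since $m\ge2$, it also gives
$(m-2Y)'\ge-2\varphi(m-2Y)$, so $Y<m/2$. At a first zero of $Y'$ we
would have $Y''=\varphi'(m-2Y)+(m-2)Y/r^2>0$, which is impossible.
Next, $(\log G)''=(2Y-m)/r^2<0$.

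Since $\varphi$ increases,
$r^m\varphi=\int_0^r(k^2-\varphi^2)t^mdt\ge(k^2-\varphi(r)^2)r^n/n$.
By \eqref{ric} this means $r\varphi'\le\varphi$. The last claim
follows from $g=m\alpha+\varphi'(1)$.
\end{proof}

In particular $\alpha r\le\varphi(r)\le\alpha$ on $[0,1]$, whence
\begin{equation}\label{vb}
e^{-2\alpha(1-r)}\le v(r)^2\le e^{-\alpha(1-r^2)},\qquad 0\le r\le1 .
\end{equation}

\section{Some estimates for the distance from the ball}
The quantities that will appear in Section 4 are
\[
E(s)=\min\{s,1\}-\Big(\frac{|\Omega\cap B_s|}{\kappa_n}\Big)^{1/n}\ge0,
\qquad
I_\eps=\int_0^\infty e^{-\eps(1-s)_+}E(s)\,ds,
\]
where $0\le\eps\le1$. We estimate them through a truncated moment of
inertia. For $b>0$ let $F_b(t)=t^2/2$ if $t\le b$, and
$F_b(t)=bt-b^2/2$ if $t\ge b$. We define
\[
\M=\fint_\Omega F_1(|x|)\,dx-\fint_BF_1(|y|)\,dy .
\]

\begin{lemma}\label{cheb}
Let $0\le r_0\le1/(nw_1)$. Then $I_\eps\le K\M$, where
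\[
K=K(\eps,r_0)=\max\left\{
\frac{\int_{r_0}^1e^{-\eps(1-r)}(r-r_0)\,dr}{\int_{r_0}^1nr^n(r-r_0)\,dr},\
\frac{\eps\int_{r_0}^1(r-r_0)(1-r)\,dr}{\int_{r_0}^1nr^m(r-r_0)(1-r)\,dr}
\right\}.
\]
In particular $I_0\le\frac{n+2}{2n}\M$.
\end{lemma}
\begin{proof}
Hyperplane sections of $\Omega$ have area at most $P(\Omega)/2$. So,
for $x$ uniformly distributed in $\Omega$ and $|\nu|=1$, the
nonnegative variable $h(\nu)-x\cdot\nu$ has density at most
$P(\Omega)/(2|\Omega|)$. Its mean $h(\nu)$ is therefore at least
$|\Omega|/P(\Omega)=1/(nw_1)$, and $B_{r_0}\subset\Omega$.

By the Brunn--Minkowski inequality,
$s\mapsto(|\Omega\cap B_s|/\kappa_n)^{1/n}$ is concave. Write its
inverse on $[0,1[$ as $r+q(r)$. Then $q$ is convex, nonnegative, and
zero on $[0,r_0]$. Put $\Gamma(r)=\int_0^{q(r)}\min\{t,1-r\}\,dt$. We
have
\begin{align*}
\M&=\int_0^1nr^m\big[F_1(r+q)-F_1(r)\big]dr
=\int_0^1\big[nr^nq+nr^m\Gamma\big]dr,\\
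I_\eps&=\int_0^1\int_r^{r+q}e^{-\eps(1-s)_+}ds\,dr
\le\int_0^1\big[e^{-\eps(1-r)}q+\eps\Gamma\big]dr .
\end{align*}
On $]r_0,1[$ the functions $q/(r-r_0)$ and
\[
\frac{\Gamma}{(r-r_0)(1-r)}
=\frac q{r-r_0}\int_0^1\min\Big\{\frac{tq}{1-r},1\Big\}dt
\]
are nondecreasing, and so are $r^ne^{\eps(1-r)}$ and $r^m$. We
conclude by applying Chebyshev's integral inequality with the weight
$e^{-\eps(1-r)}(r-r_0)$ to the terms in $q$, and with the weight
$(r-r_0)(1-r)$ to the terms in $\Gamma$.
\end{proof}

To bound $\M$ we use the constants
\[
\begin{array}{c|cccc}
n&3&4&5&n\ge6\\ \hline
b_n&5/3&39/20&11/5&(n+1)\sqrt{\pi/(2n)}-1\\
\beta_n&39/20&5/2&11/4&b_n+1
\end{array}
\]
The mean of $|\omega_1|$ over $S^n$ is
$\Gamma(\frac{n+1}2)/(\sqrt\pi\,\Gamma(\frac n2+1))$, with $\Gamma$ now
Euler's function. It is at most $\sqrt{2/(\pi n)}$, and equals
$\frac4{3\pi},\frac38,\frac{16}{15\pi}$ for $n=3,4,5$. Hence
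\begin{equation}\label{bn}
\frac\pi2\fint_{S^n}|\omega_1|\,d\omega\le\frac{b_n+1}{n+1}.
\end{equation}

\begin{lemma}\label{elem}
If $\lambda_1,\dots,\lambda_n>0$ and $\prod_i\lambda_i=1$, then
$\sum_iF_{b_n}(\lambda_i-1)\le\beta_n\sum_i(\lambda_i-1)$.
\end{lemma}
\begin{proof}
We drop the index $n$ and put $\phi(t)=\beta(t-\log(1+t))-F_b(t)$. The
claim is that $\sum_i\phi(\lambda_i-1)\ge0$. We have $\phi(0)=0$ and
$\phi'(t)=\beta t/(1+t)-\min\{t,b\}$. For $n\ge6$, $\phi'$ has the
sign of $t$, so $\phi\ge0$. For $n=4,5$ the only local minimum of
$\phi$ other than $0$ is at $t=b/(\beta-b)$. Its value is
\[
b+\frac{b^2}2-\beta\log\frac\beta{\beta-b},
\]
which exceeds $0.06$ for $n=4$ and $0.19$ for $n=5$. So again
$\phi\ge0$.

Let $n=3$. The function $\psi(s)=\phi(e^{-s}-1)$ vanishes at $0$ and
satisfies $\psi''=(\beta+1)e^{-s}-2e^{-2s}>0$ for $s\ge0$. It is thus
convex and superadditive. At most two of the $\lambda_i$ are less than
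$1$, so
\[
\sum_{\lambda_i<1}\phi(\lambda_i-1)
\ge2\psi\Big(\frac12\sum_{\lambda_i>1}\log\lambda_i\Big)
\ge\sum_{\lambda_i>1}2\psi\Big(\frac12\log\lambda_i\Big).
\]
It is therefore enough to treat the triples $(t^{-2},t,t)$ with
$0<t<1$, that is, to prove
\[
F_{5/3}(t^{-2}-1)+(1-t)^2\le\tfrac{39}{20}(t^{-2}+2t-3).
\]
If $t^{-2}\le8/3$, we divide by $(1-t)^2$ and put $y=1/t$. The
inequality becomes
$\frac12y^2(1+y)^2+1-\frac{39}{20}(y^2+2y)\le0$. The left-hand side is
convex for $y\ge1$, and it is negative at $y=1$ and at
$y=1.64>\sqrt{8/3}$. If $t^{-2}\ge8/3$, then $t<0.62$ and the
inequality becomes
\[
\frac{17}{60t^2}+\frac{59}{10}t-t^2-\frac{683}{180}\ge0 .
\]
This function is convex on $]0,0.62]$. At $t=0.48$ its value exceeds
$0.036$ and its derivative lies in $]-0.19,0[$. Its tangent line at
that point is therefore positive on $]0,0.62]$.
\end{proof}

The next proof combines the Brenier map with a Poincar\'e inequality,
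a strategy used for stability problems by Figalli, Maggi and Pratelli
\cite{fmp}. We need good constants, and we obtain them by lifting the
ball to a sphere.

\begin{prop}\label{moment}
We have
\begin{equation}\label{M1}
\M\le\frac n{n+2}\,\eta+\frac{n\beta_n}{n+1}\,\delta .
\end{equation}
\end{prop}
\begin{proof}
Both sides are continuous in the Hausdorff metric, so we may assume
that $\Omega$ is smooth and uniformly convex. By \cite{br,ca,ur} there
is a diffeomorphism $T:\overline B\to\overline\Omega$ whose
differential is symmetric and positive definite, with $\det DT=1$. Let
$\lambda_i$ and $e_i$ be the eigenvalues and orthonormal eigenvectors
of $DT$. By the divergence theorem,
\begin{equation}\label{trace}
\fint_B\sum_i(\lambda_i-1)=n\fint_{S^{n-1}}T(y)\cdot y-n\le n\delta .
\end{equation}
Let $x_*$ be the Steiner point of $\Omega$ and $\|\cdot\|$ the gauge
of $\Omega-x_*$. Then $(T-x_*)\cdot y\le\|T-x_*\|\,h_*(y)$ and
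$\fint_B\|T-x_*\|^2=\frac n{n+2}$. The Cauchy--Schwarz inequality
gives
\begin{equation}\label{corr}
\fint_BT\cdot y\le\frac n{n+2}(1+\eta).
\end{equation}

Let $N=n+1$. The projection $\omega\mapsto y$ of
$S^N\subset\R^{n+2}$ on the first $n$ coordinates carries the uniform
probability on $S^N$ to the uniform probability on $B$. We regard $T$
as a map on $S^N$. It has mean zero, and
$\nabla T=\sum_i\lambda_i\,e_i\otimes e_i^\top$, where $e_i^\top$ is
the component of $e_i$ tangent to $S^N$. Put $s_i=|e_i^\top|\le1$.
Linear functions are eigenfunctions on $S^N$ for the first positive
eigenvalue $N$, so
\begin{equation}\label{lin}
\fint T\cdot y=\frac1N\fint\sum_is_i^2\lambda_i,\qquad
\frac n{n+2}=\fint|y|^2=\frac1N\fint\sum_is_i^2 .
\end{equation}

Let $\mathcal G$ be the Green function of $S^N$ with respect to the
uniform probability. For a tangent field $Z$ put
$\mathcal RZ(\omega)=\fint\nabla_{\omega'}\mathcal G(\omega,\omega')
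\cdot Z(\omega')\,d\omega'$. This is the function of mean zero whose
gradient is the orthogonal projection of $Z$ on gradient fields. Hence
$\fint|\mathcal RZ|^2\le\frac1N\fint|Z|^2$. At geodesic distance
$\vartheta$, the vector $\nabla_{\omega'}\mathcal G$ is tangent to the
geodesic from $\omega'$ to $\omega$ and has length
$\sin^{-n}\vartheta\int_\vartheta^\pi\sin^nt\,dt$. The mean of this
length over $\omega$ is $\pi/2$. Thus, for $\zeta$ tangent at
$\omega'$, \eqref{bn} gives
\[
\fint|\nabla_{\omega'}\mathcal G(\omega,\omega')\cdot\zeta|\,d\omega
\le\frac\Lambda N|\zeta|,\qquad \Lambda=b_n+1>2 .
\]
We split $\nabla T$ according to
$\lambda_i=\min\{\lambda_i,\Lambda\}+(\lambda_i-\Lambda)_+$, and apply
$\mathcal R$ to each component. We obtain $T=T_1+T_2$, with
\[
\fint|T_1|^2\le\frac1N\fint\sum_is_i^2\min\{\lambda_i,\Lambda\}^2,
\qquad
\fint|T_2|\le\frac\Lambda N\fint\sum_is_i(\lambda_i-\Lambda)_+ .
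\]
Now $F_1(|T|)\le\frac12|T_1|^2+|T_2|$. Using \eqref{lin},
\begin{align*}
\M-\fint T\cdot y+\frac n{n+2}
&\le\frac1N\fint\sum_i\Big[\frac{s_i^2}2
\big(\min\{\lambda_i,\Lambda\}-1\big)^2
+(\Lambda s_i-s_i^2)(\lambda_i-\Lambda)_+\Big]\\
&\le\frac1N\fint\sum_iF_{b_n}(\lambda_i-1).
\end{align*}
Lemma \ref{elem}, \eqref{trace} and \eqref{corr} give \eqref{M1}.
\end{proof}

In dimension three we also need a bound for sets far from the ball.

\begin{lemma}
If $n=3$, then
\begin{equation}\label{M2}
\M\le\eta+\frac15 .
\end{equation}
\end{lemma}
\begin{proof}
A log-concave probability density on $[0,1]$ has variance at most
$1/12$. Indeed, it exceeds the density $Ce^{2bt}$ with the same mass
and mean only on an interval. Its variance is therefore at most that
of the latter, which is $(b^{-2}-\sinh^{-2}b)/4\le1/12$. Applying this
to the one-dimensional marginals of $\Omega$, we get
\[
\fint_\Omega|x|^2\le3\fint_{S^2}\frac{(h_*(\nu)+h_*(-\nu))^2}{12}\,d\nu
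\le(1+\eta)^2 .
\]
Since $F_1(\sqrt t)$ is concave and increasing,
$\M\le F_1(1+\eta)-\frac3{10}=\eta+\frac15$.
\end{proof}

\section{Upper bounds for $\lambda(\alpha,\Omega)$}
\subsection{Web functions}
We first dispose of the cases covered by the classical method.

\begin{lemma}\label{web}
Suppose that $\Omega$ is not a ball, and that either $w_2\ge w_1$ or
$w_1>1+\alpha/n$. Then $\lambda(\alpha,\Omega)<\lambda(\alpha,B)$.
\end{lemma}
\begin{proof}
In the second case $J(1)=\kappa_n(n\alpha w_1-k^2)>0$, because
$k^2\le\alpha^2+n\alpha$.

In the first case let $d\le1$ be the distance to $\de\Omega$. When
nonempty, the set $\{d>t\}$ has support function at most $h-t$. Since
$\mu\ge1$, \eqref{sigma} and \eqref{af} give
$P(\{d>t\})\le P(\Omega)(1-t)^m$. Equality cannot hold for almost
every $t\in[0,1]$, because $|\Omega|<P(\Omega)/n$. By the coarea
formula,
\[
J(v(1-d))>P(\Omega)\Big[\alpha-\int_0^1(v'^2+k^2v^2)r^mdr\Big]=0 .
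\qedhere
\]
\end{proof}

In the rest of this section we assume
\begin{equation}\label{hyp}
w_2<w_1\le1+\frac\alpha n .
\end{equation}
By \eqref{lc} we have $1<1/\mu\le w_1^{1/m}$. Hence
$\mu^{-1}\le1+\frac\alpha{nm}$ and $\mu^{-2}\le1+\frac{2\alpha}{nm}$.
We claim that
\begin{equation}\label{ybar}
n\varphi(1/\mu)\le2m\alpha,\qquad
Y(1/\mu)\le\overline Y:=\min\Big\{\frac m2,\frac{4\alpha}3\Big\}.
\end{equation}
Since $\varphi'\le m/2$ on $[1,+\infty[$, we have
$\varphi(1/\mu)\le\alpha+\frac\alpha{2n}$, which gives the first
inequality. The second needs a proof only if $\alpha\le3m/8$. In that
case Lemma \ref{bessel} gives
$Y(1/\mu)\le\alpha\mu^{-2}\le\alpha(1+\frac3{4n})$.

\subsection{Test functions depending on the support function}
For $0<c<1$ we put $\gamma=1-c$ and
\[
A=\int_c^1\big(v'^2+k^2v^2-2\alpha vv'\big)r^mdr .
\]
Completing the square, and integrating by parts, we obtain respectively
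\begin{equation}\label{A}
A=\int_c^1\big[g+(\alpha-\varphi)^2\big]G\,dr
=\alpha\int_c^1v^2\,d(r^m)+G(c)\big(\alpha-\varphi(c)\big).
\end{equation}

\begin{prop}\label{test}
Assume \eqref{hyp} and $c^m\ge1/4$. Then there is a Lipschitz function
$u$ such that
\[
\frac{J(u)}{n\kappa_n}\ge A(a-X)
-X\big[\overline YG(c)-\alpha(1-c^m)\big]
-2\alpha g\gamma^2\int_0^\infty G(\min\{c+\gamma s,1\})E(s)\,ds .
\]
\end{prop}
\begin{proof}
\emph{Step 1: definition of $u$.} Consider the increasing concave
$C^1$ function
\[
\tau(s)=\begin{cases}
c+\gamma s,&0\le s\le1,\\
1+\frac1\alpha\log\big(1+\alpha\gamma(s-1)\big),&s\ge1,
\end{cases}
\]
and define
\[
\psi(x)=\max_{|\nu|=1}\big[x\cdot\nu-h(\nu)+\tau(h(\nu))\big],\qquad
\Omega_t=\{x\in\Omega:\psi(x)<t\}.
\]
The function $\psi$ is convex, $|D\psi|=1$ almost everywhere, and
$\psi>c$ on $\de\Omega$. When nonempty, $\Omega_t$ has support
function at most $h-(\tau(h)-t)_+$. By \eqref{af}, the ratio
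$p(t)=P(\Omega_t)/P(\Omega)$ then satisfies
\begin{equation}\label{p1}
p(t)^{1/m}\le1-\int(\tau(h)-t)_+\,d\sigma .
\end{equation}
Put $D=\int(c+\gamma h-\tau(h))\,d\sigma$, so that $0\le D\le\gamma$,
and $\bar c=c+D$. Dropping the positive part in \eqref{p1} and using
\eqref{sigma}, we get
\begin{equation}\label{p2}
p(t)^{1/m}\le\bar c+\mu(t-c)\qquad\text{if }\Omega_t\ne\emptyset .
\end{equation}
In particular $\psi\ge c-\bar c/\mu$ in $\Omega$. We take $u=f(\psi)$,
where
\[
f(t)=\begin{cases}
v(c)\,v(t-c+\bar c/\mu)/v(\bar c/\mu),&t\le c,\\
v(t),&c\le t\le1,\\
e^{\alpha(t-1)},&t\ge1 .
\end{cases}
\]

Let $V(t)=|\Omega_t|/\kappa_n$. By the coarea formula,
$\kappa_nV'(t)=\mathcal H^{n-1}(\Omega\cap\{\psi=t\})$ for almost
every $t$. If $\Omega_t\neq\emptyset$, its boundary contains the
disjoint sets $\Omega\cap\{\psi=t\}$ and $\de\Omega\cap\{\psi<t\}$.
Hence, for almost every $t$,
\[
\kappa_nV'(t)\le P(\Omega)p(t),\qquad
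\mathcal H^{n-1}(\de\Omega\cap\{\psi\ge t\})
\ge P(\Omega)(1-p(t))+\kappa_nV'(t).
\]
The first inequality, \eqref{p2} and the equation for $v$ give
\[
\int_{\Omega_c}\big(|Du|^2+k^2u^2\big)dx
\le P(\Omega)\,v(c)^2\,\bar c^{\,m}\varphi(\bar c/\mu).
\]
The second one, with the layer-cake formula on $\de\Omega$, then
yields
\begin{equation}\label{split}
\frac{J(u)}{n\kappa_n}\ge w_1\mathcal P-\mathcal V,
\end{equation}
where
\begin{gather*}
\mathcal P=\alpha v(c)^2+\alpha\int_c^\infty(1-p)\,d(f^2)
-v(c)^2\bar c^{\,m}\varphi(\bar c/\mu),\\
\mathcal V=\frac1n\int_c^\infty Q\,dV,\qquad
Q=f'^2+k^2f^2-2\alpha ff' .
\end{gather*}

\emph{Step 2: the perimeter term.} Let $\chi=(1-c^m)/\gamma$. By the
inequality of the arithmetic and geometric means,
\begin{equation}\label{chi}
\chi\ge mc^{(m-1)/2}\ge m/2 .
\end{equation}
We estimate separately the contributions of the three ranges of $t$.

By $r\varphi'\le\varphi$ and \eqref{ybar}, the derivative of
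$r^m\varphi(r/\mu)$ is at most $2\alpha mr^{m-1}$ for $r\le1$. As
$r^m$ is convex,
\begin{equation}\label{r1}
\bar c^{\,m}\varphi(\bar c/\mu)\le c^m\varphi(c/\mu)+2\alpha\chi D .
\end{equation}
For $c\le t\le1$, from \eqref{p2}, $p\le1$ and \eqref{chi} we get
\begin{equation}\label{r2}
p(t)\le\big((1-\mu)c+\mu t\big)^m+mD\le(1-\mu)c^m+\mu t^m+2\chi D .
\end{equation}
For $t\ge1$ the integral in \eqref{p1} is at most $\gamma$, so that
$1-p(t)\ge\chi\int(\tau(h)-t)_+d\sigma$. If $s\ge1$ and
$y=\alpha\gamma(s-1)$, then
\[
\int_1^{\tau(s)}(\tau(s)-t)\,d(f^2)
=\frac{y+y^2/2-\log(1+y)}\alpha
\ge\frac{2(y-\log(1+y))}\alpha=2\big(c+\gamma s-\tau(s)\big).
\]
Consequently
\begin{equation}\label{r3}
\int_1^\infty(1-p)\,d(f^2)\ge2\chi D .
\end{equation}
When \eqref{r1}--\eqref{r3} are inserted in $\mathcal P$, the terms
containing $D$ cancel. Integrating by parts and using \eqref{A}, we
are left with
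\[
\mathcal P\ge\mu A+(1-\mu)\alpha(1-c^m)
-G(c)\big[\varphi(c/\mu)-\mu\varphi(c)-(1-\mu)\varphi(1)\big].
\]
Since $Y$ is increasing,
$\varphi(c/\mu)-\varphi(r)\le Y(c/\mu)(1/r-\mu/c)$ for every $r>0$.
Taking $r=c$ and $r=1$, we see that the last bracket is at most
$(1-\mu)Y(c/\mu)\le(1-\mu)\overline Y$. Therefore
\begin{equation}\label{P}
w_1\mathcal P\ge w_2A-X\big[\overline YG(c)-\alpha(1-c^m)\big].
\end{equation}

\emph{Step 3: the volume term.} The function $Q$ is continuous and
positive on $[c,+\infty[$. We check that
\begin{equation}\label{Q}
0\le Q'\le2\alpha gf^2 .
\end{equation}
For $t\ge1$ this is clear, as $Q=gf^2$. For $c\le t\le1$ put
$q=\alpha-\varphi$, so that $Q'=2v^2[\varphi(g+q^2)-q\varphi']$. Here
$t\ge1/2$, and Lemma \ref{bessel} gives
$q\le\min\{\alpha(1-t),m/2\}$. Thus
$q\varphi'\le\alpha\varphi\le g\varphi$ and $\varphi q^2\le gq$, which
proves \eqref{Q}.

For $s\ge0$, the set $(1-\tau'(s))\Omega+\tau'(s)(\Omega\cap\overline{B_s})$
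has support function at most
\[
h-\tau'(s)(h-s)_+\le h-(\tau(h)-\tau(s))_+,
\]
by the concavity of $\tau$. It is therefore contained in the closure
of $\Omega_{\tau(s)}$. The Brunn--Minkowski inequality gives
\[
V(\tau(s))^{1/n}\ge\min\{\tau(s),1\}-\tau'(s)E(s).
\]
With $V_0(t)=\min\{t,1\}^n$, we deduce that $V(c)\ge V_0(c)$ and
\[
V_0(\tau(s))-V(\tau(s))\le n\min\{\tau(s),1\}^m\tau'(s)E(s).
\]
Note that $\frac1n\int_c^\infty Q\,dV_0=A$, and that
$f(\tau(s))\tau'(s)=\gamma$ for $s\ge1$. Integrating by parts and
using \eqref{Q},
\[
\mathcal V\le A+\frac1n\int_c^\infty Q'\,(V_0-V)\,dt
\le A+2\alpha g\gamma^2\int_0^\infty G(\min\{c+\gamma s,1\})E(s)\,ds .
\]
Since $w_2-1=a-X$, the claim follows from this, \eqref{split} and
\eqref{P}.
\end{proof}

\subsection{Two geometric criteria}
A suitable choice of $c$ eliminates $\alpha$ altogether.

\begin{theo}\label{crit}
Assume \eqref{hyp}. Then $\lambda(\alpha,\Omega)<\lambda(\alpha,B)$ if
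one of the following conditions holds.
\begin{itemize}
\item[(i)] For some $t\in\,]0,1]$ we have $X/t+tI_0<a$.
\item[(ii)] For some $\eps>0$ with $\eps e^\eps\le1$ and $m\eps\le2$
we have
\[
\eps e^{\eps/2}I_\eps+\frac{1-\eps e^\eps}{\eps e^{\eps/2}}\,X<a-X .
\]
\end{itemize}
\end{theo}
\begin{proof}
For $z\in\,]0,1]$ let $c=c(z)\in\,]0,1[$ be the unique solution of
\begin{equation}\label{cz}
\alpha(1-c^m)=z\,\overline Y\,G(c).
\end{equation}
It depends continuously on $z$. Since $\overline Y\le4\alpha/3$ and
$G(c)\le c^m$, we have $c^m\ge3/7$, so Proposition \ref{test} applies.

By Lemma \ref{bessel}, $\log G$ is concave in $r$ and $\log v$ is
concave in $r^m$. Jensen's inequality in the two expressions
\eqref{A} gives
\[
A\ge g\gamma\sqrt{G(c)},\qquad A\ge\alpha(1-c^m)v(c).
\]
Writing $\eps_1=2\alpha\gamma$, we obtain
\begin{equation}\label{JA}
\frac{J(u)}{n\kappa_nA}\ge a-X-\frac{1-z}{zv(c)}X
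-\frac{\eps_1}{\sqrt{G(c)}}\int_0^\infty
G(\min\{c+\gamma s,1\})E(s)\,ds .
\end{equation}
Moreover \eqref{cz}, \eqref{chi} and $\overline Y\le m/2$ give
\begin{equation}\label{e2}
\eps_2:=\eps_1c^{-(m-1)/2}\le z\,c\,v(c)^2 .
\end{equation}

Assume (i). By \eqref{e2}, $\eps_1/\sqrt{G(c)}\le zv(c)$, and the
integral in \eqref{JA} is at most $I_0$. If $zv(c(z))=t$ for some $z$,
then $z\ge t$ and the right-hand side of \eqref{JA} is at least
$a-X/t-tI_0>0$. Otherwise $v(c(1))<t$ by continuity, and for $z=1$ the
right-hand side is at least $a-X-tI_0>0$.

Assume (ii), and take $z=\eps e^\eps$. We first show that
$\eps_2\le\eps$. By \eqref{vb},
$v(c)^2\le e^{-\eps_1\sqrt c}=\exp(-\eps_2c^{m/2})$. If $\eps_2>\eps$,
then $c^{m/2}\ge1-m\gamma/2$ and $m\eps\le2$ would give
\[
c\,v(c)^2\le\exp(-\gamma-\eps c^{m/2})\le e^{-\eps},
\]
contradicting \eqref{e2}. Hence, by \eqref{e2} and \eqref{vb},
\begin{equation}\label{coef}
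\frac{\eps_1^2}{G(c)}\le z\eps_2\le\eps^2e^\eps,\qquad
zv(c)\ge ze^{-\eps_1/2}\ge\eps e^{\eps/2}.
\end{equation}

Next we show that $\theta:=\eps_1+m\gamma\ge\eps$. We may suppose that
$m\gamma<\eps$, and it is enough to check that $\theta e^\theta\ge z$.
By \eqref{cz} and \eqref{vb},
$\alpha m\gamma\ge z\overline Yc^me^{-\eps_1}$. If $\overline Y=m/2$,
this gives $\theta e^\theta\ge\eps_1e^{\eps_1}+m\gamma\ge zc^m+m\gamma\ge z$.
If $\overline Y=4\alpha/3$, it gives
\[
\theta e^\theta\ge\tfrac43z\,c^me^{m\gamma}
\ge\tfrac43z(1-m\gamma^2)\ge z,
\]
because $m\gamma^2<\eps^2/2<1/4$.

As $G$ is log-concave, with $G(1)=1$ and $G'(1)=2\alpha+m$, we
conclude that $G(c+\gamma s)\le e^{-\theta(1-s)}\le e^{-\eps(1-s)}$
for $s\le1$. So the integral in \eqref{JA} is at most $I_\eps$. By
\eqref{coef} and (ii), $J(u)>0$.
\end{proof}

\section{The reverse Faber--Krahn inequality}
\begin{theo}\label{main}
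Let $n\ge3$, let $\Omega$ be a bounded convex open set of $\R^n$, and
let $\alpha>0$. Then
\[
\lambda(\alpha,\Omega)\le\lambda(\alpha,\Omega^\#),
\]
and equality holds if and only if $\Omega$ is a ball.
\end{theo}
\begin{proof}
We normalize $\Omega$ as in Section 2 and suppose that it is not a
ball. By Lemma \ref{web} we may assume \eqref{hyp}. It remains to
verify one of the conditions of Theorem \ref{crit}.

Put $\xi=X/a\in\,]0,1[$ and $\vartheta=1/(n-2)$. By \eqref{lc} and
H\"older's inequality,
$w_2\ge w_1^{1-\vartheta}w_{n-1}^\vartheta
\ge1+a^{1-\vartheta}\delta^\vartheta$, that is,
\begin{equation}\label{da}
\delta\le a(1-\xi)^{n-2}.
\end{equation}
Since $w_2<w_1$, \eqref{lc} also gives $w_{n-1}\le w_{n-2}$. Hence
\eqref{eta} yields $\eta\le\big(1+\frac{n-1}{2(n+1)}\big)\delta$. By
Proposition \ref{moment} and Lemma \ref{cheb},
\begin{equation}\label{Cn}
\M\le\frac n{n+2}C_n\delta,\qquad I_0\le\frac{C_n}2\delta,\qquad
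C_n=1+\frac{n-1}{2(n+1)}+\frac{n+2}{n+1}\beta_n .
\end{equation}

\emph{The case $n\ge5$.} We have
\begin{equation}\label{big}
C_n<\frac{n-1}2\Big(\frac{n-1}{n-2}\Big)^{n-2}.
\end{equation}
Indeed $C_5=109/24<128/27$. For $n\ge6$,
$C_n\le\frac32+(n+2)\sqrt{\pi/(2n)}<1.2\,(n-1)$, while the right-hand
side of \eqref{big} exceeds $1.22\,(n-1)$. Inequality \eqref{big} says
that $C_ns(1-s)^{n-2}<1/2$ for all $s\in[0,1]$. By \eqref{da} and
\eqref{Cn}, condition (i) follows from
\begin{equation}\label{ci}
\frac\xi t+\frac{tC_n}2(1-\xi)^{n-2}<1 .
\end{equation}
If $\xi\le1/2$, this holds with $t=2\xi$. If $\xi\ge1/2$, it holds
with $t=1$, because $C_n(1-\xi)^{n-3}\le2^{3-n}C_n<2$.

\emph{The case $n=4$.} Here $C_4=4.3$. If $\xi\ge3/5$, then \eqref{ci}
holds with $t=1$. Otherwise we use (ii). We have
\[
K(\eps,0)=\max\Big\{\frac32\,\frac{\eps-1+e^{-\eps}}{\eps^2},\
\frac{5\eps}4\Big\},
\]
and the first entry is the larger one for $\eps=2/5$ and $\eps=1/2$.
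By Lemma \ref{cheb}, \eqref{da} and \eqref{Cn}, condition (ii) follows
from
\begin{align*}
0.924\,(1-\xi)^2+1.826\,\xi&<1\qquad\text{if }\eps=2/5,\\
1.177\,(1-\xi)^2+1.274\,\xi&<1\qquad\text{if }\eps=1/2 .
\end{align*}
The left-hand sides are convex in $\xi$. The first inequality holds at
$\xi=0$ and $\xi=1/4$, and the second at $\xi=1/4$ and $\xi=3/5$. This
covers all $\xi\le3/5$.

\emph{The case $n=3$.} Now $a-X=\delta$. We apply (ii) with the root
$\eps=0.56714\ldots$ of $\eps e^\eps=1$, for which
$\eps e^{\eps/2}<0.7531$. It is enough to prove that
\begin{equation}\label{goal}
0.7531\,K(\eps,r_0)\,\M<\delta
\qquad\text{for some }r_0\le\frac1{3w_1}.
\end{equation}
The first entry in the definition of $K(\eps,r_0)$ equals
\[
\frac{\eps(1-r_0)-1+e^{-\eps(1-r_0)}}
{\eps^2\big(\frac35-\frac34r_0+\frac3{20}r_0^5\big)},
\]
and the second equals
$\eps/\big[\frac34(1+r_0)^2+\frac3{20}(1-r_0)^2\big]$. Hence
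\[
K(\eps,\tfrac14)<0.595,\qquad K(\eps,\tfrac15)<0.615,\qquad
K(\eps,0)<0.696 .
\]
For these three values of $r_0$, \eqref{goal} follows respectively
from
\[
\M\le2.23\,\delta,\qquad \M\le2.15\,\delta,\qquad \M\le1.9\,\delta .
\]
The estimates \eqref{M1}, \eqref{M2} and \eqref{eta} read
\begin{equation}\label{three}
\M\le\frac35\eta+\frac{117}{80}\delta,\qquad
\M\le\eta+\frac15,\qquad
\eta\le\delta+\frac{w_2^2-w_1}{4w_2},
\end{equation}
with $w_2=1+\delta$. We distinguish three ranges of $w_1$.

If $w_1\le4/3$, we take $r_0=1/4$. By \eqref{Cn},
$\M\le\frac35C_3\delta=2.2125\,\delta$.

If $4/3\le w_1\le5/3$, we take $r_0=1/5$. From
$1/w_2\ge\frac53-\frac{25}{36}w_2$ we get
\[
\eta\le\delta+\frac{w_2}4-\frac1{3w_2}\le\frac{40\delta-2}{27}.
\]
Averaging the two bounds for $\M$ in \eqref{three} with weights $3/4$
and $1/4$,
\[
\M\le\frac7{10}\eta+\frac{351}{320}\delta+\frac1{20}
\le\Big(\frac{28}{27}+\frac{351}{320}\Big)\delta<2.14\,\delta .
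\]

If $w_1\ge5/3$, we take $r_0=0$. By \eqref{lc},
$w_2\ge\sqrt{w_1}>1.29$. So $\delta>0.29$ and
$\eta\le\delta+\frac12(w_2-\sqrt{w_1})\le1.5\,\delta-0.145$. Therefore
$\M\le1.5\,\delta+0.055<1.7\,\delta$.

Thus \eqref{goal} holds in all three ranges, and the theorem is
proved.
\end{proof}

\begin{rem}
The theorem can be read as an isoperimetric inequality for a trace
embedding. For $k>0$ let $S_k(\Omega)$ be the largest constant such
that
\[
S_k(\Omega)\int_{\de\Omega}u^2d\mathcal H^{n-1}
\le\int_\Omega\big(|Du|^2+k^2u^2\big)dx,\qquad u\in H^1(\Omega).
\]
For $\alpha=S_k(\Omega^\#)$ we have $\lambda(\alpha,\Omega^\#)=-k^2$.
Hence $S_k(\Omega)\le S_k(\Omega^\#)$ for every bounded convex open
set of $\R^n$, $n\ge3$, with equality only for balls.
\end{rem}

\begin{rem}
The shells of \cite{fk} show that convexity cannot be dropped from
Theorem \ref{main}. The assumption $n\ge3$ enters our proof through
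Lemma \ref{bessel} and through \eqref{da}, and we do not treat the
planar case here.
\end{rem}

\begin{thebibliography}{99}
\bibitem{afk} P.~R.~S. Antunes, P. Freitas, D. Krej\v ci\v r\'ik,
\emph{Bounds and extremal domains for Robin eigenvalues with negative
boundary parameter}, Adv. Calc. Var. 10 (2017).

\bibitem{ba} M. Bareket, \emph{On an isoperimetric inequality for the
first eigenvalue of a boundary value problem}, SIAM J. Math. Anal. 8
(1977).

\bibitem{bnt} B. Brandolini, C. Nitsch, C. Trombetti, \emph{An upper
bound for nonlinear eigenvalues on convex domains by means of the
isoperimetric deficit}, Arch. Math. 94 (2010).

\bibitem{br} Y. Brenier, \emph{Polar factorization and monotone
rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44
(1991).

\bibitem{bd} F. Brock, D. Daners, \emph{Conjecture concerning a
Faber--Krahn inequality for Robin problems}, Oberwolfach Rep. 4
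(2007).

\bibitem{bfnt} D. Bucur, V. Ferone, C. Nitsch, C. Trombetti, \emph{A
sharp estimate for the first Robin--Laplacian eigenvalue with negative
boundary parameter}, Rend. Lincei Mat. Appl. 30 (2019).

\bibitem{ca} L.~A. Caffarelli, \emph{Boundary regularity of maps with
convex potentials II}, Ann. of Math. 144 (1996).

\bibitem{dpg} F. Della Pietra, N. Gavitone, \emph{Sharp bounds for the
first eigenvalue and the torsional rigidity related to some
anisotropic operators}, Math. Nachr. 287 (2014).

\bibitem{fnt1} V. Ferone, C. Nitsch, C. Trombetti, \emph{On a
conjectured reverse Faber--Krahn inequality for a Steklov-type
Laplacian eigenvalue}, Commun. Pure Appl. Anal. 14 (2015).

\bibitem{fnt2} V. Ferone, C. Nitsch, C. Trombetti, \emph{On the
maximal mean curvature of a smooth surface}, C. R. Math. Acad. Sci.
Paris 354 (2016).

\bibitem{fmp} A. Figalli, F. Maggi, A. Pratelli, \emph{A mass
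transportation approach to quantitative isoperimetric inequalities},
Invent. Math. 182 (2010).

\bibitem{fk} P. Freitas, D. Krej\v ci\v r\'ik, \emph{The first Robin
eigenvalue with negative boundary parameter}, Adv. Math. 280 (2015).

\bibitem{gkp} N. Gavitone, D. Krej\v ci\v r\'ik, G. Paoli, \emph{A
reverse Faber--Krahn inequality for the Robin Laplacian with negative
boundary parameter: small coupling in all dimensions},
arXiv:2606.24341.

\bibitem{pp} K. Pankrashkin, N. Popoff, \emph{Mean curvature bounds
and eigenvalues of Robin Laplacians}, Calc. Var. Partial Differential
Equations 54 (2015).

\bibitem{pw} L.~E. Payne, H.~F. Weinberger, \emph{Some isoperimetric
inequalities for membrane frequencies and torsional rigidity}, J.
Math. Anal. Appl. 2 (1961).

\bibitem{po} G. P\'olya, \emph{Two more inequalities between physical
and geometrical quantities}, J. Indian Math. Soc. 24 (1960).

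\bibitem{sch} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski
theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{ur} J. Urbas, \emph{On the second boundary value problem for
equations of Monge--Amp\`ere type}, J. Reine Angew. Math. 487 (1997).

\bibitem{zh} L. Zhao, \emph{An isoperimetric inequality for the first
Robin eigenvalue with a negative boundary parameter},
arXiv:2612.01460.
\end{thebibliography}
\end{document}
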